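\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\OO}{\mathcal O}
\newcommand{\JJ}{\mathcal J}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Proj}{\mathbb P}
\newcommand{\Th}{\Theta}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sing}{\operatorname{Sing}}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Identities between translates of a theta function]
{Polynomial identities between translates of a theta function,
the Schottky problem and multisecants of Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H42; Secondary 14K25, 14F18}

\begin{document}
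\begin{abstract}
We show that a polynomial identity of any degree between $r$ translates
of the theta function of a $g$-dimensional principally polarized abelian
variety implies $\dim\Sing\Th\ge g-r+2$, provided that each difference of
the shifts generates a Zariski dense subgroup. The same bound holds for
identities involving derivatives. For indecomposable varieties with $g\ge5$
we prove that such an identity between six translates exists exactly for
Jacobians, and between five translates exactly for hyperelliptic Jacobians.
We also show that one $(m+2)$-secant $m$-plane of the Kummer variety,
subject to the same condition on differences, implies
$\dim\Sing\Th\ge g-2m-2$.
\end{abstract}

\maketitle

Fay's trisecant identity \cite{F} is a quadratic relation between six
translates of the theta function of a Jacobian. Beauville and Debarre
\cite{BD1} proved that a principally polarized abelian variety $(A,\Th)$
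satisfying one such relation, or its limit, the KP equation, has the
Andreotti--Mayer property $\dim\Sing\Th\ge g-4$. These relations in fact
characterize Jacobians: see \cite{Sh} for the KP equation, \cite{D3} for a
trisecant whose differences generate a dense subgroup, and \cite{Kr} for an
arbitrary trisecant. All these proofs depend on the specific bilinear form
of the relation.

In this paper we show that the form of the relation can be dropped from the
hypotheses, keeping only the number of translates. Consider a relation
$$F\bigl(\theta(z+a_1),\ldots,\theta(z+a_r)\bigr)=0,$$
where $F$ is an arbitrary non-zero homogeneous polynomial and each $a_i-a_j$,
$i\neq j$, generates a Zariski dense subgroup of $A$. We prove that
$$\dim\Sing\Th\ge g-r+2.$$
More generally, the points $a_i$ can be replaced by a finite scheme of length
$r$, so the result covers algebraic differential and difference equations
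for $\theta$ (Theorem \ref{boundthm}). We then prove that an indecomposable
$(A,\Th)$ of dimension $g\ge5$ satisfies a relation between six translates
if and only if it is a Jacobian, and a relation between five translates if
and only if it is a hyperelliptic Jacobian (Theorem \ref{sixthm}).

The same method applies to $m$-planes meeting the Kummer variety in $m+2$
points. The examples of Jacobians ($m=1$) and Prym varieties ($m=2$) suggest
that such a plane should force $\dim\Sing\Th\ge g-2m-2$. This circle of
questions goes back to Beauville and Debarre; see \cite{BD2}, \cite{D1},
\cite{D2} for earlier results and \cite{Ab} for families of multisecants.
We prove the bound for all $m$ under the above condition on differences.
On a simple abelian variety we also prove a weaker bound with no condition
on the points (Theorem \ref{secthm}).

Our main tool is the variety of singular points of linear combinations of
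the translates. For two translates, the remark that the ratio of their
gradients along a curve of tangency trivializes a line bundle of degree zero
goes back to Mumford \cite{Mu} (see also \cite{CG}). Lemma \ref{keylem}
extends this remark. The characterization of Jacobians also uses recent
results on generic vanishing subschemes \cite{MP}, \cite{HJ}, \cite{Ch},
recalled in section \ref{gvsec}. The idea of applying them to ideals that
measure singularities of theta divisors is taken from \cite{MP} and \cite{HJ}.
Sections \ref{boundsec} and \ref{secsec} do not depend on these results.

Some condition on the differences is necessary in Theorem \ref{boundthm}
(see the end of section \ref{boundsec}). Krichever's theorem needs no such
condition, so it is not contained in ours. We work over $\C$, and lower
bounds for dimensions are vacuous when they are negative.

\section{Identities and singularities of the theta divisor}\label{boundsec}

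In this section we attach to an identity a subvariety of a projective bundle
over $A$. Cutting it by hyperplanes produces singular points of $\Th$.

\subsection{Definitions}

Write $A=\C^g/(\Z^g+\tau\Z^g)$, and let $\Th$ be the divisor of the Riemann
theta function $\theta$. We set $\Th_a=\Th-a$ and $L_a=\OO_A(\Th_a)$, and we
identify $A$ with $\Pic^0(A)$ by $a\mapsto L_a\otimes L_0^{-1}$.

Let $\Ga\subset\C^g$ be a finite subscheme of length $r$ which embeds into
$A$, and let $\OO_\Ga$ be its algebra of functions. Consider the map
$$\si_\Ga:\C^g\to\OO_\Ga,\qquad \si_\Ga(z)=\theta(z+t)|_{t\in\Ga}.$$
If $\Ga=\{a_1,\ldots,a_r\}$, its components are the functions
$\theta(z+a_i)$. In general they are translates of linear combinations of
derivatives of $\theta$. An \emph{identity on $\Ga$} is a non-zero
homogeneous polynomial on the vector space $\OO_\Ga$ that vanishes on the
image of $\si_\Ga$.

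We call $\Ga$ \emph{admissible} if none of its subschemes of length $2$ lies
in a translate of a proper algebraic subgroup of $A$. This means that
\begin{enumerate}
\item the difference of any two distinct points of $\Ga$ generates a Zariski
dense subgroup of $A$;
\item no non-zero tangent vector to $\Ga$ is parallel to a proper abelian
subvariety.
\end{enumerate}
If $A$ is simple, the only requirement is that no two distinct points of
$\Ga$ differ by a torsion point.

\subsection{The incidence variety}

For $m,n\in\Z^g$ we have
$$\si_\Ga(z+m+\tau n)=\exp(-\pi i\,n\cdot\tau n-2\pi i\,n\cdot z)\,
\rho(n)\,\si_\Ga(z),$$
where $\rho(n)$ is multiplication by $\exp(-2\pi i\,n\cdot t)\in\OO_\Ga$.
Thus $\si_\Ga$ is a section of a bundle $E_\Ga$ of rank $r$ on $A$, the tensor
product of $L_0$ and the flat bundle with monodromy $\rho$.

Let $P_\Ga$ be the projective variety of pairs $(z,\la)$, where $z\in A$ and
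$\la$ is a non-zero functional on $E_\Ga|_z$ taken up to a scalar. It carries
a tautological surjection $E_\Ga\to\OO(1)$. Since $\rho(n)$ does not depend
on $z$, the rule $(z,\la)\mapsto\la$ defines locally a holomorphic map
$$\pi:P_\Ga\to\Proj(\OO_\Ga^*),$$
unique up to monodromy.

A subscheme $\Ga'\subset\Ga$ gives a monodromy invariant subspace
$\Proj(\OO_{\Ga'}^*)$, whose preimage under $\pi$ is $P_{\Ga'}$. In particular,
for a point $a\in\Ga$ the section $P_a\simeq A$ is a fiber of $\pi$.
Suppose that $\Ga'$ has length $r-1$ and that its ideal in $\OO_\Ga$ is
supported at $a$. Then the kernel of $E_\Ga\to E_{\Ga'}$ is $L_a$, and
$P_{\Ga'}$ is the zero divisor of the composition $L_a\to E_\Ga\to\OO(1)$.
We call these divisors the \emph{faces} of $P_\Ga$. They all have the same
numerical class, which we denote by $h$.

\begin{lem}\label{keylem}
Let $\Ga$ be admissible of length $r\ge2$. Then every irreducible closed
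subvariety $W\subset P_\Ga$ of positive dimension meets a face.
\end{lem}

\begin{proof}
Suppose that $W$ meets no face. Then $\OO(1)|_W\simeq L_a|_W$ for every
$a\in\Ga$. Since $\OO(1)$ is ample on the fibers over $A$, the map $W\to A$ is
finite. Let $\widetilde W$ be a resolution of $W$. The map $\widetilde W\to A$
is not constant, so the kernel $K$ of $A=\Pic^0(A)\to\Pic^0(\widetilde W)$ is a
proper algebraic subgroup. It contains all differences of points of $\Ga$.
Hence $\Ga$ is supported at one point $a$.

Let $N$ be the socle of $\OO_\Ga$. On $W$ the composition
$L_a\otimes N\to E_\Ga\to\OO(1)\simeq L_a$ is given by a constant functional on
$N$. It does not vanish on any line in $N$, because each such line defines a
face. So $\dim N=1$. Choose an ideal $J\supset N$ of length $2$. It is not
killed by the maximal ideal, so as a module it is isomorphic to $\OO_\De$,
where $\De\subset\Ga$ is given by a tangent vector $u\neq0$. The subbundle
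$JE_\Ga\simeq E_\De$ is an extension
$$0\to L_a\to E_\De\to L_a\to0.$$
Its class is the Kodaira--Spencer class of the family $(L_t)$ in the direction
$u$, that is, $u\in T_0A=H^1(A,\OO_A)$. The map to $\OO(1)$ splits this
extension on $\widetilde W$. Therefore $u$ is tangent to $K$, which contradicts
admissibility.
\end{proof}

Let $Z_\Ga\subset P_\Ga$ be the closed subset given by the equations
$$\la(\si_\Ga(z))=0,\qquad \la(d\si_\Ga(z))=0.$$
For $\Ga'\subset\Ga$ we have $Z_\Ga\cap P_{\Ga'}=Z_{\Ga'}$, and for a point $a$
we have $Z_a=\Sing\Th_a$. We denote by $Z^0_\Ga\subset Z_\Ga$ the subset where
$\si_\Ga(z)=0$.

\subsection{The bound}\label{boundsub}

Assume that $\Ga$ is admissible and that there is an identity on $\Ga$.
Then the Zariski closure $X\subset\Proj(\OO_\Ga)$ of the image of $\si_\Ga$ is
a proper irreducible subvariety. Let $X^*\subset\Proj(\OO_\Ga^*)$ be its dual
variety, so that $\dim X^*\le r-2$. Both are invariant under monodromy. Hence
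$X^*$ is invariant under the Zariski closure $G\subset GL(\OO_\Ga^*)$ of the
monodromy group, and $\pi^{-1}(X^*)$ is a well-defined closed analytic, and
therefore algebraic, subset of $P_\Ga$.

For general $z$ the point $[\si_\Ga(z)]$ is a smooth point of $X$. If $\la$ is a
tangent hyperplane at this point, then $(z,\la)\in Z_\Ga$. So
$Z_\Ga\cap\pi^{-1}(X^*)$ maps onto $A$, and we can fix an irreducible closed
subvariety
\begin{equation}\label{Weq}
W\subset Z_\Ga\cap\pi^{-1}(X^*),\qquad \dim W\ge g.
\end{equation}
If $W$ meets $P_a$, then the theorem on the dimension of fibers, applied to the
local holomorphic map $\pi:W\to X^*$, gives
\begin{equation}\label{fibereq}
\dim\Sing\Th\ \ge\ \dim(W\cap P_a)\ \ge\ \dim W-\dim X^*\ \ge\ g-r+2.
\end{equation}

Let $\De\subset\Ga$ have length $2$. The identity component $G^0$ acts on the
line $\Proj(\OO_\De^*)$, and its only fixed points there are the points of the
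support of $\De$. Indeed, if $\De=\{a,b\}$, then the character
$n\mapsto\exp(2\pi i\,n\cdot(a-b))$ has infinite order, since $a-b$ is not a
torsion point. If $\De$ is a tangent vector, then some $\rho(n)$ acts on the
line by a non-trivial unipotent transformation.

\begin{lem}\label{linelem}
Assume that $g\ge r-2$, and let $\De\subset\Ga$ have length $2$. If $W$ meets
$P_\De$, then it meets $P_a$ for some $a\in\De$.
\end{lem}

\begin{proof}
If $W\cap P_\De$ has positive dimension, we apply Lemma \ref{keylem} to $\De$.
Otherwise let $w$ be a point of this finite set, and put $\la=\pi(w)$.
The map of germs $(W,w)\to(X^*,\la)$ is finite. Since $\dim W\ge\dim X^*$, its
image contains an irreducible component $Y$ of the germ $(X^*,\la)$.

Suppose that $\la$ is not fixed by $G^0$. Then some vector field coming from
the Lie algebra of $G$ is non-zero at $\la$. Its local flow preserves the line
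$\Proj(\OO_\De^*)$ and every branch of $X^*$. Hence $Y$ contains the germ of
this line at $\la$. So $W\cap P_\De$ is not finite, a contradiction.
\end{proof}

\begin{thm}\label{boundthm}
Let $(A,\Th)$ be a principally polarized abelian variety of dimension $g$.
If $\theta$ satisfies an identity on an admissible scheme of length $r$, then
$$\dim\Sing\Th\ge g-r+2.$$
\end{thm}

\begin{proof}
Clearly $r\ge2$, and we can assume that $g\ge r-2$. We claim that for
$j=r,r-1,\ldots,2$ there is a subscheme $\Ga_j\subset\Ga$ of length $j$ such
that $W\cap P_{\Ga_j}$ is non-empty of dimension at least $g-r+j$.
For $j=r$ this is \eqref{Weq}. If it holds for some $j\ge3$, then a component
of maximal dimension has positive dimension. By Lemma \ref{keylem} it meets a
face $P_{\Ga_{j-1}}$ of $P_{\Ga_j}$, and the dimension drops by at most one.
This proves the claim. By Lemma \ref{linelem}, $W$ meets some $P_a$, and we
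conclude by \eqref{fibereq}.
\end{proof}

For example, the KP equation in Hirota's form is a quadratic relation between
the six functions
$$\theta,\quad\theta_x,\quad\theta_y,\quad\theta_{xx},\quad
\theta_{xxx}-\theta_t,\quad\theta_{xxxx}-4\theta_{xt}+3\theta_{yy}.$$
They are the components of $\si_\Ga$ for a scheme supported at the origin.
So for simple $A$ we recover the bound $g-4$ of \cite{BD1}, and we see that any
other homogeneous relation between these functions implies the same bound.

\begin{cor}\label{smoothcor}
Assume that $\Th$ is smooth. Let $a$ generate a Zariski dense subgroup of $A$,
and let $u$ be a vector not tangent to a proper abelian subvariety. Then each
of the two families
$$\frac{\theta(z+(j-1)a)\,\theta(z+(j+1)a)}{\theta(z+ja)^2},\qquad\quad
\partial_u^{\,j+1}\log\theta(z)\qquad(j=1,\ldots,g)$$
is a transcendence basis of the field $\C(A)$.
\end{cor}

\begin{proof}
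After clearing denominators, an algebraic relation would give an identity on an
admissible scheme of length $g+2$.
\end{proof}

Taking $g+1$ of these functions we get an identity of length $g+3$ on every $A$.
So Theorem \ref{boundthm} is sharp for smooth theta divisors. It is also sharp
for $r=5$ and $r=6$, as the next section shows.

The admissibility assumption cannot be omitted. For any $g+2$ points
$a_i\in\Q^g$, a suitable power of each ratio $\theta(z+a_i)/\theta(z+a_1)$ is a
rational function on $A$. Hence these $g+2$ translates satisfy an identity,
even when $\Th$ is smooth.

\section{Identities of length five and six}

In this section $(A,\Th)$ is indecomposable and $g\ge5$. We show that among six
translates satisfying an identity there are three that meet in a very
degenerate way. The multiplier ideal of these three translates then defines a
generic vanishing subscheme.

\subsection{Generic vanishing subschemes}\label{gvsec}

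We will use the following known results.

\begin{thm}\label{knownthm}
\textup{(i)} One has $\dim\Sing\Th\le g-3$, and equality holds only for
Jacobians of hyperelliptic curves.

\textup{(ii)} Let $R\subset A$ be a closed subscheme with $1\le\dim R\le g-2$.
Assume that $H^i(A,I_R\otimes M)=0$ for all $i>0$ and all line bundles $M$
numerically equivalent to $2\Th$. Then $(A,\Th)$ is the Jacobian of a smooth
curve or the intermediate Jacobian of a smooth cubic threefold.
\end{thm}

The inequality in (i) is due to Ein and Lazarsfeld \cite{EL}, and the case of
equality to Meng--Popa \cite{MP} and Huang--Jiang \cite{HJ}. Part (ii) combines
two statements. First, by \cite{MP} and \cite{HJ} the scheme $R$ is integral
and nondegenerate, and $I_R(\Th)$ is a generic vanishing sheaf. Second, up to
sign and translation such a subscheme is a locus $W_d$ in a Jacobian or the Fano
surface of a cubic threefold. This is the generic vanishing conjecture of
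Pareschi and Popa, proved in \cite{MP}. We need it only in codimension $2$, $3$
and $4$. The first two of these cases were obtained earlier, in \cite{PP} and
in \cite{CMPS}, \cite{Ch} respectively.

\subsection{Three translates}

Nadel's theorem gives the vanishing required in (ii) for the multiplier ideal
$\JJ(D)$ of a divisor $D\equiv c\Th$ with $c<2$. We need the limit case $c=2$.

\begin{lem}\label{vanlem}
Let $\{a_1,a_2,a_3\}$ be admissible, and set
$$D_t=(\tfrac23+t)\Th_{a_1}+(\tfrac23-t)\Th_{a_2}+\tfrac23\Th_{a_3}.$$
For small rational $t>0$ the ideal $\JJ=\JJ(D_t)$ does not depend on $t$, and
$H^i(A,\JJ\otimes M)=0$ for all $i>0$ and all $M\equiv2\Th$.
\end{lem}

\begin{proof}
Let $\mu:A'\to A$ be a log resolution of $\sum\Th_{a_j}$. The coefficients of
$\mu^*D_t$ are affine functions of $t$, so $\lfloor\mu^*D_t\rfloor$ is constant
for small $t>0$. This proves the first assertion.

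Since $\Pic^0(A)$ is divisible, there is a line bundle $M_t\equiv2\Th$ which is
$\Q$-linearly equivalent to $D_t$. Choose $N\ge2$ such that
$ND_t\in|M_t^N|$. Let $Y$ be a resolution of the cyclic cover of $A'$ defined
by $\mu^*(ND_t)$, and let $f:Y\to A$ be the resulting generically finite map.
The direct image of $\omega_Y$ on $A'$ has
$\omega_{A'}\otimes\mu^*M_t(-\lfloor\mu^*D_t\rfloor)$ as a direct summand
(see \cite[\S3]{EV}). Hence
$$f_*\omega_Y=(\JJ\otimes M_t)\oplus\mathcal F$$
for some coherent sheaf $\mathcal F$. By the theorems of Green--Lazarsfeld
\cite{GL1}, \cite{GL2} and Simpson \cite{Si}, for $i,k>0$ the locus
$$V^i_k=\{\xi\in\Pic^0(A):\ h^i(f_*\omega_Y\otimes\xi)\ge k\}$$
is a finite union of translates of proper abelian subvarieties by torsion
points.

Let $V$ be an irreducible component of the locus of $\xi$ where
$H^i(\JJ\otimes M_t\otimes\xi)\neq0$, and let $k$ be the generic value of
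$h^i(f_*\omega_Y\otimes\xi)$ on $V$. At the general point of any larger
irreducible set the first summand has no $H^i$, while $h^i$ of the second
summand does not exceed its generic value on $V$. So $V$ is a component of
$V^i_k$.

Now suppose that $\{M\equiv2\Th:\ H^i(\JJ\otimes M)\neq0\}$ is non-empty for
some $i>0$, and fix one of its components. It is a coset of a proper abelian
subvariety $B$, and for every small rational $t>0$ it contains a twist of $M_t$
by a torsion line bundle. Comparing two values of $t$, we find that a non-zero
multiple of $a_1-a_2$ lies in $B$. This contradicts admissibility.
\end{proof}

\begin{prop}\label{threeprop}
Let $\Ga=\{a_1,a_2,a_3\}$ be admissible, and assume that
$\dim Z^0_\Ga\ge g-2$. Then $(A,\Th)$ is a Jacobian or the intermediate
Jacobian of a cubic threefold.
\end{prop}

\begin{proof}
Let $\theta_j$ be a local equation of $\Th_{a_j}$. Over a common zero of the
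$\theta_j$ at which their differentials span a space of dimension $k$, the fiber
of $Z^0_\Ga$ is $\Proj^{2-k}$. Hence for some $k\in\{0,1,2\}$ there is a smooth
irreducible locally closed subvariety $S\subset A$ of codimension $4-k$ along
which the $\theta_j$ vanish and their differentials have rank $k$.

At the generic point of $S$ choose a regular system of parameters
$u_1,\ldots,u_k$, $v_1,\ldots,v_{4-2k}$, with the $u_i$ taken among the
$\theta_j$. Then every $\theta_j$ lies in $(u_1,\ldots,u_k)+I_S^2$. Consider the
monomial valuation $\nu$ with $\nu(u_i)=2$ and $\nu(v_i)=1$. Its log discrepancy
is $2k+(4-2k)=4$. On the other hand $\nu(\theta_j)\ge2$ for all $j$, so
$\nu(D_t)\ge4$. Thus $(A,D_t)$ is not klt along $S$, and the subscheme $R$
defined by the ideal $\JJ$ of Lemma \ref{vanlem} contains $S$. In particular,
$\dim R\ge g-4\ge1$.

The divisors $\Th_{a_j}$ are prime and distinct, and their coefficients in $D_t$
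are less than $1$. So $\dim R\le g-2$. It remains to apply Lemma \ref{vanlem}
and Theorem \ref{knownthm}(ii).
\end{proof}

\subsection{Characterization of Jacobians}

\begin{thm}\label{sixthm}
Let $(A,\Th)$ be an indecomposable principally polarized abelian variety of
dimension $g\ge5$.

\textup{(i)} It is the Jacobian of a smooth curve if and only if $\theta$
satisfies an identity on an admissible set of six points.

\textup{(ii)} It is the Jacobian of a hyperelliptic curve if and only if
$\theta$ satisfies an identity on an admissible set of five points.
The ``if'' part holds for any admissible scheme of length five.
\end{thm}

\begin{proof}
Let $A$ be the Jacobian of $C$. Take $p_1,\ldots,p_4\in C$, choose $\zeta$ with
$2\zeta=p_4-p_1-p_2-p_3$, and set $b_i=\zeta+p_i$ for $i=1,2,3$. Fay's identity
has the form $\sum c_i\theta(z+b_i)\theta(z-b_i)=0$. Up to sign, the differences
of the six points $\pm b_i$ are
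$$p_i-p_j,\qquad p_4-p_k,\qquad p_4+p_i-p_j-p_k,\qquad \{i,j,k\}=\{1,2,3\}.$$
Since $C$ generates $A$ and $A$ has only countably many algebraic subgroups,
these six points form an admissible set for very general $p_1,\ldots,p_4$.
If $C$ has a hyperelliptic involution $\iota$, take $p_3=\iota p_2$,
$p_4=\iota p_1$ and $\zeta=-p_1$. We get an identity on the five points $0$,
$\pm(p_2-p_1)$, $\pm(\iota p_2-p_1)$. For very general $p_1,p_2$ they form an
admissible set, for the same reason.

The converse in (ii) follows from Theorems \ref{boundthm} and
\ref{knownthm}(i). To prove the converse in (i), let $\Ga=\{a_1,\ldots,a_6\}$ be
an admissible set carrying an identity. By the same two theorems we can assume
that
$$\dim\Sing\Th=g-4.$$
In particular, $A$ is not the intermediate Jacobian of a cubic threefold, whose
theta divisor has only one singular point \cite{B}.

We use the notation of section \ref{boundsub}. Since $W$ meets some $P_a$, all
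the inequalities in \eqref{fibereq} are equalities. Thus $\dim W=g$ and $X^*$ is
a hypersurface in $\Proj^5$. The group $G^0$ is a torus acting on the six
coordinates $\la_j$ by distinct characters. After renumbering the points, we can
choose a one-parameter subgroup of $G^0$ acting on these coordinates with
weights $w_1<\cdots<w_6$.

\medskip
\noindent\emph{Step 1. The variety $W$ meets $P_{a_3}$ or $P_{a_4}$.}
Let $W'\subset W$ be an irreducible closed subvariety of dimension greater than
$g-4$, and let $\Ga'\subset\Ga$ be the smallest subset with
$W'\subset P_{\Ga'}$. It has at least two points, because $W\cap P_a$ has
dimension at most $g-4$. By Lemma \ref{keylem}, $W'$ meets a face of $P_{\Ga'}$,
and by minimality it is not contained in this face. So $h\cdot W'$ is
numerically equivalent to a non-zero effective cycle. Applying this four times,
we see that $h^4\cdot W$ is numerically non-zero. Hence $W$ meets the
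intersection of any four faces of $P_\Ga$, and in particular it meets
$P_{\{a_3,a_4\}}$. Now Lemma \ref{linelem} applies.

\medskip
Fix $i\in\{3,4\}$ and $x\in W\cap P_{a_i}$, and let $e_i=\pi(x)$ be the
corresponding coordinate point. The fiber of $\pi|_W$ has dimension $g-4$ at
$x$. So we can choose a holomorphic germ $\varphi:(W,x)\to(\C^{g-4},0)$ such
that
\begin{equation}\label{finiteeq}
(\pi,\varphi):(W,x)\to(X^*,e_i)\times(\C^{g-4},0)
\end{equation}
is finite. Both sides have dimension $g$. Therefore the image contains
$Y\times(\C^{g-4},0)$ for some irreducible component $Y$ of the germ
$(X^*,e_i)$.

\medskip
\noindent\emph{Step 2. The branch $Y$ contains the germ of a coordinate plane.}
The five affine coordinates $y_j=\la_j/\la_i$ at $e_i$ have weights $w_j-w_i$.
At least two of these weights are positive and at least two are negative. The
unit circle in our one-parameter subgroup is connected and fixes $e_i$, so it
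preserves $Y$. Taking a suitable Fourier component of a local equation of $Y$,
we obtain a local equation $f$ all of whose monomials have the same weight $w$.
It has no constant term. If $w\ge0$, then $f$ vanishes on the plane spanned by
two axes of negative weight. If $w\le0$, then it vanishes on the plane spanned
by two axes of positive weight.

\medskip
Write this plane as $\Pi=\Proj(\OO_{\Ga'}^*)$, where $\Ga'\subset\Ga$ has three
points.

\medskip
\noindent\emph{Step 3. One has $\dim Z^0_{\Ga'}\ge g-2$.}
Since \eqref{finiteeq} is finite, there is an irreducible germ $W_1\subset W$ of
dimension $g-2$ that maps onto $(\Pi,e_i)\times(\C^{g-4},0)$. It lies in
$Z_\Ga\cap P_{\Ga'}=Z_{\Ga'}$. The hypersurface $\la(\si_{\Ga'}(z))=0$ in
$P_{\Ga'}$ is smooth where $\si_{\Ga'}(z)\neq0$, and the points of
$Z_{\Ga'}\setminus Z^0_{\Ga'}$ are critical points of its local projection to
$\Pi$. By Sard's theorem their images form a set of measure zero. If $W_1$ were
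not contained in $Z^0_{\Ga'}$, a dense open subset of $W_1$ would consist of
such points, and its image in $\Pi$ would have positive measure. Hence
$W_1\subset Z^0_{\Ga'}$.

\medskip
By Proposition \ref{threeprop}, $(A,\Th)$ is a Jacobian.
\end{proof}

We do not know whether (i) remains true for non-reduced admissible schemes of
length six. For these we obtain only the inequality $\dim\Sing\Th\ge g-4$.

\section{Multisecants of the Kummer variety}\label{secsec}

In this section $(A,\Th)$ is arbitrary and $\kappa:A\to\Proj^{2^g-1}$ is the map
given by $|2\Th|$. By Riemann's addition formula, the points
$\kappa(a_1),\ldots,\kappa(a_k)$ are linearly dependent if and only if there is
a non-trivial relation
$$\sum_{i=1}^k c_i\,\theta(z+a_i)\,\theta(z-a_i)=0.$$
Theorem \ref{boundthm} applies when the set $\{\pm a_i\}$ is admissible. Using
the form of the relation we can weaken this assumption, and for simple $A$ we
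can remove it at the cost of a worse bound.

\begin{thm}\label{secthm}
Let $m\ge1$, and let $\kappa(a_1),\ldots,\kappa(a_{m+2})$ be distinct points
lying on an $m$-plane.

\textup{(i)} If each $a_i-a_j$, $i\neq j$, generates a Zariski dense subgroup
of $A$, then $\dim\Sing\Th\ge g-2m-2$.

\textup{(ii)} If $A$ is simple, then $\dim\Sing\Th\ge g-(m+1)(m+2)$, with no
further assumption on the points.
\end{thm}

\begin{proof}
Passing to a minimal dependent subset, we get a relation as above with
$3\le k\le m+2$ and all $c_i\neq0$. It suffices to prove the bounds $g-2k+2$ and
$g-k(k-1)$, so we can assume that $g\ge2k-2$. Set
$\Ga=\{a_1,\ldots,a_{k-1}\}$, and let
$T=\Th_{a_1}\cap\cdots\cap\Th_{a_{k-1}}$ be the zero scheme of $\si_\Ga$.

We claim that $\dim Z^0_\Ga\ge g-k$. Suppose not. Then the locus in $T$ where
the differentials of the $k-1$ equations are dependent has dimension less than
$g-k$. So $T$ is a complete intersection of dimension $g-k+1\ge2$, regular in
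codimension one. It is therefore normal and connected, hence integral. The
relation shows that $\theta(z+a_k)\theta(z-a_k)$ vanishes on $T$. Thus
$H^0(I_T\otimes L_b)\neq0$ for $b=a_k$ or $b=-a_k$.

On the other hand, $I_T\otimes L_b$ has a Koszul resolution with terms
$\bigwedge^jE_\Ga^\vee\otimes L_b$, $1\le j\le k-1$. For $j=1$ this term is a
sum of non-trivial elements of $\Pic^0(A)$, because $b\notin\Ga$. For $j\ge2$ it
is a sum of anti-ample line bundles. In both cases its $H^{j-1}$ vanishes. Hence
$H^0(I_T\otimes L_b)=0$, and this contradiction proves the claim.

Now consider non-empty subsets $\Ga'\subset\Ga$ for which there is an
irreducible closed subvariety $W\subset Z^0_\Ga\cap P_{\Ga'}$ with
$$\dim W\ge g-2k+1+n,\qquad n=|\Ga'|.$$
By the claim, $\Ga$ is such a subset. Choose a minimal one. If $n=1$, then
$\dim\Sing\Th\ge g-2k+2$ and we are done. If $n\ge2$, then $W$ has positive
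dimension, and by minimality it meets no face of $P_{\Ga'}$. Under the
assumption of (i) this contradicts Lemma \ref{keylem}, so (i) is proved.

Suppose that $A$ is simple and $n\ge2$. The first paragraph of the proof of
Lemma \ref{keylem} shows that the differences of the points of $\Ga'$ are
torsion points. Choose an isogeny $f:A'\to A$ such that all $f^*L_a$ with
$a\in\Ga'$ are isomorphic to one of them, say $L'$. The translates of $\theta$
give sections $s_a\in H^0(A',L')$, which are eigenvectors of $\ker f$ with
distinct characters.

The pull-back of $P_{\Ga'}$ to $A'$ is $A'\times\Proj^{n-1}$. A component of the
preimage of $W$ is complete and avoids the coordinate hyperplanes, so it has the
form $S\times\{(\la_a)\}$ with all $\la_a\neq0$. Thus the divisor of
$s=\sum\la_as_a$ is singular along $S$, which has codimension at most $2k-1-n$.
The translates of $s$ by $\ker f$ span the same space as the $s_a$. Choose $n$
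of them that form a basis. The divisors of all the $s_a$ are singular along the
intersection of the corresponding $n$ translates of $S$.

We have $n(2k-1-n)\le k(k-1)$, and we can assume that $k(k-1)\le g$. In a simple
abelian variety of dimension $g$, two irreducible subvarieties whose dimensions
add up to at least $g$ always meet (see \cite[Ch.~8]{D4}). So our intersection
is non-empty and has codimension at most $k(k-1)$. Since $f$ is \'etale, this
proves (ii).
\end{proof}

\begin{cor}
Let $A$ be simple and $\Th$ smooth. Then any $k$ distinct points of the Kummer
variety are linearly independent if $k(k-1)\le g$. The same holds for
$2k-2\le g$ if they are the images of points no two of which differ by a
torsion point.
\end{cor}

\begin{proof}
For $k\ge3$ apply Theorem \ref{secthm} with $m=k-2$.
\end{proof}

\end{document}
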